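\documentclass{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}

\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\dist}{\operatorname{dist}}

\title[Testing $L^p$ growth against tubes]{A note on testing the $L^{p}$ growth of eigenfunctions and quasimodes against tubes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Tacy estimated the $L^p$ norms of Laplacian quasimodes on thickened submanifolds and proposed a family of tube-like quasimodes as the source of sharp examples on general subsets. We prove that on an analytic manifold this family determines the best $L^p$ estimate, up to a constant, for every $p>2$ and uniformly over any subanalytic family of sets or weights. At $p=2$ we lose at most $\sqrt{\log(1/h)}$, and for smooth metrics at most $h^{-\epsilon}$. We deduce the exact order of growth near each individual analytic submanifold for all $p\geq2$. The method also gives the Mizohata--Takeuchi inequality for the sphere, with no loss, for semialgebraic sets of bounded complexity in every dimension.
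\end{abstract}
\maketitle

Let $(M,g)$ be a closed Riemannian manifold of dimension $n\geq2$ with positive Laplacian $\Delta$. For small $h$ let $\mathcal Q_h$ consist of the spectrally localised quasimodes
$$u=1_{[1/2,2]}(h\sqrt\Delta)u,\qquad \norm u_{L^2}+h^{-1}\norm{(h^2\Delta-1)u}_{L^2}\leq1.$$
These include the normalised eigenfunctions of frequency $h^{-1}$. Given a weight $w\geq0$, for instance the indicator function of an $h$-dependent set, we would like to know the size of
$$N_p(w)=\sup_{u\in\mathcal Q_h}\Big(\int_M|u|^pw\Big)^{1/p}.$$
Tacy \cite{T} treated the sets $\Sigma_\beta=\{x\mid \dist(x,\Sigma)\leq h^\beta\}$, where $\Sigma$ is a submanifold of dimension $k$. She saturated her bounds with quasimodes concentrated on tubes, and gave a heuristic for selecting the extremal tube for any other subset. This note has two aims.
\begin{enumerate}
\item To prove that such tubes determine $N_p(w)$ whenever $w$ has bounded geometric complexity.
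\item To replace the estimates on $\Sigma_\beta$, which are sharp for the worst $\Sigma$, by estimates that are sharp for each $\Sigma$.
\end{enumerate}

To state the known estimates put
$$p_c=\frac{2(n+1)}{n-1},\qquad F(b)=\frac{(n-1)b}{2}-\frac{(n+1)b-1}{p}.$$
For $\frac12\leq\beta\leq1$ one has $N_p(1_{\Sigma_\beta})\lesssim h^{-\sigma}$ with
\begin{equation}\label{known}
\sigma=\begin{cases}F(1)&p\geq p_c,\\ F(\frac12)-\frac{1}{p}(\beta-\frac12)&k=n-1,\ 2\leq p\leq\frac{2n}{n-1},\\ F(\beta)&\text{otherwise},\end{cases}
\end{equation}
except for a logarithmic loss when $k=n-2$. For $\beta\leq\frac12$ the only general bound is Sogge's \cite{S88} for the whole manifold. The closest earlier results are the following.
\begin{itemize}
\item Burq and Zuily \cite{BZ} proved \eqref{known} for $p=2$. Tacy \cite{T} and Krupchyk \cite{Kr} treated all $p$, and in \cite{Kr} the codimension two logarithm occurs only at $p=2$.
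\item The estimates on $\Sigma$ itself go back to Burq, G\'erard and Tzvetkov \cite{BGT}. They improve on curved hypersurfaces \cite{BGT,Hu,HT}. Wang and Zhang \cite{WZ} showed that their codimension two logarithm can be removed for analytic data but not for smooth data.
\item For $p=2$ in $\R^n$ our question is related to the Mizohata--Takeuchi conjecture. Barcel\'o, Bennett and Carbery \cite{BBC} proved optimal single-scale estimates for radial weights. Hao, Wang and Zhang \cite{HWZ} proved the conjecture for indicator functions of planar sets of bounded complexity. For general weights it fails by a power \cite{C}.
\end{itemize}

For $h\leq L\leq1$ we always write
$$\rho=(hL)^{1/2},\qquad\theta=(h/L)^{1/2}.$$
An \emph{$L$-tube} is the $\rho$-neighbourhood of a geodesic segment of length $L$. With $w(T)=\int_Tw$, set
$$\tau_p(w,L)=\rho^{-\frac{n-1}2}\sup_{L\text{-tubes }T}w(T)^{1/p},\qquad \tau_p(w)=\sup_{h\leq L\leq1}\tau_p(w,L).$$
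Our comparison of $N_p$ with $\tau_p$ follows four observations.
\begin{description}
\item[Observation 1] Every $L$-tube carries a quasimode of height $\rho^{-\frac{n-1}2}$, so $N_p\gtrsim\tau_p$.
\item[Observation 2] On a ball of radius $\rho$, the directions in which $w$ is almost invariant form a convex set. Waves with these directions see only the average of $w$ over the ball.
\item[Observation 3] Waves with other directions cross some feature of $w$. If $w$ has bounded complexity, this accounts for a total time $O(L)$.
\item[Observation 4] At each point we can therefore assign each direction its own scale $L$. Different scales produce different heights, and for $p>2$ they can be summed without loss.
\end{description}
Observations 2 and 3 are modelled on Guth's transverse equidistribution and his division of wave packets into tangent and transverse ones \cite{G}. The summation uses off-diagonal $TT^\star$ estimates in the spirit of Keel and Tao \cite{KT}.

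Section \ref{results} states the results and applies them to $\Sigma_\beta$. Section \ref{examples} gives the lower bound and shows that some hypothesis on $w$ is needed. Section \ref{scale} makes Observations 2 and 3 precise, and Section \ref{sum} proves the upper bounds.

\section{$L^p$ estimates on tame sets}\label{results}

A family $(w_s)_{s\in\R^N}$ of integrable weights is \emph{tame} if $M$ is covered by the interiors of finitely many closed coordinate cubes, in each of which $(x,s)\mapsto w_s(x)$ is globally subanalytic (see \cite{DM}). We are in the \emph{analytic case} if $g$ is real analytic in the same coordinates. A family of sets is tame if its indicator functions are. Examples are semialgebraic weights of bounded complexity, and the small neighbourhoods of a compact subanalytic set, however singular, in an analytic manifold. The small neighbourhoods of a smooth closed submanifold are tame in Fermi coordinates.

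All constants below are independent of $h$ and $s$, so $s$ may depend on $h$ in any way.

\begin{thm}\label{main}
Let $w$ belong to a tame family and let $2\leq p<\infty$. Then $N_p(w)\gtrsim\tau_p(w)$, and the following hold.
\begin{enumerate}
\item[(a)] In the analytic case, $N_p(w)\approx\tau_p(w)$ for every $p>2$.
\item[(b)] In the analytic case,
$$N_2(w)^2\lesssim\int_h^1\tau_2(w,L)^2\,\frac{dL}L\leq\log(1/h)\,\tau_2(w)^2.$$
\item[(c)] For smooth $g$ and every small $\epsilon>0$, $N_p(w)\lesssim_\epsilon h^{-\epsilon}\tau_p(w)$. If $p>2$, then more precisely
$$N_p(w)\lesssim_\epsilon\tau_p(w)+h^{-\epsilon}\tau_p(w,h^\epsilon).$$
\end{enumerate}
\end{thm}

We do not know whether $N_2\approx\tau_2$ always holds in the analytic case. In the smooth case it fails, by \cite[Theorem 2]{WZ}. For sets we do have a different $L^2$ estimate with no loss.

\begin{thm}\label{MT}
In the analytic case let $X$ belong to a tame family of sets. Let $\ell_X$ be the supremum of the lengths, at most $1$, of geodesic segments contained in $X$. Then
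$$\norm u_{L^2(X)}^2\lesssim\ell_X,\qquad u\in\mathcal Q_h.$$
\end{thm}

We give the consequences first. For a closed embedded submanifold $\Sigma$ of dimension $1\leq k\leq n-1$, let $m\in\{2,3,\dots,\infty\}$ be the supremum of the integers $j$ for which some unit speed geodesic satisfies $\dist(\gamma(t),\Sigma)=O(|t|^j)$ as $t\to0$. Put $\beta_m=(2-1/m)^{-1}$.

\begin{thm}\label{sigma}
Let $(M,g)$ and $\Sigma$ be analytic, $0<\beta\leq1$ and $2\leq p<\infty$. Then $N_p(1_{\Sigma_\beta})\approx h^{-\sigma}$, where $\sigma=F(1)$ if $p\geq p_c$, and for $p\leq p_c$
$$\sigma=\begin{cases}
F\big(\frac12+\frac\beta{2m}\big)&\beta\leq\beta_m,\\
F(\beta_m)-\frac1p(\beta-\beta_m)&\beta\geq\beta_m,\ k=n-1,\ p\leq\frac{2n}{n-1},\\
F(\beta)&\text{otherwise}.\end{cases}$$
The same holds for smooth $g$ and $\Sigma$ if $m<\infty$ and $p>2$.
\end{thm}

For $m=\infty$ this is \eqref{known} with no logarithm. For finite $m$ and $p<p_c$ it gains a power of $h$ whenever $\beta<\beta_m$, including the whole range $0<\beta\leq\frac12$. For hypersurfaces with finite $m$ and $p<\frac{2n}{n-1}$ it gains a power for every $\beta$.

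\begin{proof}
Put $\delta=h^\beta$. If $m<\infty$, compactness shows that along any unit speed geodesic near $\Sigma$ some derivative of order at most $m$ of the normal coordinates is bounded below. By the sublevel set estimate, a segment of length one spends time $O(r^{1/m})$ within distance $r$ of $\Sigma$. A geodesic of maximal contact attains this bound. If $m=\infty$, compactness gives a geodesic with contact of infinite order, which lies in $\Sigma$ by analyticity. Covering a tube by balls of radius $\rho$, we get
$$\sup_T|T\cap\Sigma_\beta|\approx\rho^{k-1}\min(\rho,\delta)^{n-k}\min\big(L,\max(\rho,\delta)^{1/m}\big).$$
Thus $\tau_p(1_{\Sigma_\beta},L)\approx h^{-f(b)}$, where $\rho=h^b$, $\frac12\leq b\leq1$ and
$$f(b)=\tfrac{(n-1)b}2-\tfrac1p\Big[(k-1)b+(n-k)\max(b,\beta)+\max\big(2b-1,\tfrac{\min(b,\beta)}m\big)\Big].$$
For $p\geq p_c$ this function is nondecreasing. Let $p\leq p_c$. If $\beta\leq\beta_m$, then $f$ is nondecreasing up to $\frac12+\frac\beta{2m}$, and afterwards equals the nonincreasing function $F$. If $\beta\geq\beta_m$, then $f$ increases up to $\beta_m$, has slope $\frac{n-1}2-\frac{k+1}p$ on $[\beta_m,\beta]$, and afterwards equals $F$. Hence $\max f=\sigma$.

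Theorem \ref{main} now gives all the lower bounds, and the upper bounds for $p>2$. In the smooth case we use that $f(\frac12)<\sigma$ when $m<\infty$ and $p>2$.

Let $p=2$. If $\beta\leq\beta_m$, apply Theorem \ref{MT} with $\ell_X\lesssim\delta^{1/m}$. If $\beta>\beta_m$ and $k\neq n-2$, no slope of $f$ vanishes, so the integral in Theorem \ref{main}(b) is $O(h^{-2\sigma})$.

For $k=n-2$ we use \cite[Theorem 1]{WZ}: restriction to a fixed closed analytic submanifold of codimension two has $L^2$ norm $O(h^{-1/2})$. This is proved there for smoothed spectral projectors, so it holds for quasimodes. Embed $M$ analytically in some $\R^N$, with nearest point projection $\pi_M$. For small fixed $c$ consider the analytic codimension two submanifold
$$\tilde\Sigma=\big\{\big(\pi_M(y+c\,\omega_3^2(\sin\vartheta_1,\dots,\sin\vartheta_N)),\omega,\vartheta\big)\mid y\in\Sigma\big\}\subset M\times S^2\times\mathbb T^N.$$
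Let $Y$ be a normalised highest weight harmonic on $S^2$ of degree $\lceil\delta^{-1}\rceil$. For any fixed $C$, a fixed proportion of its mass lies in $C\delta\leq\omega_3^2\leq2C\delta$. Also $u\otimes Y\otimes1$ is a quasimode of frequency comparable to $h^{-1}$. Taking $C$ large gives
$$\delta^{-2}\norm u^2_{L^2(\Sigma_\beta)}\lesssim\norm{u\otimes Y\otimes1}^2_{L^2(\tilde\Sigma)}\lesssim h^{-1},$$
which is the required bound.
\end{proof}

\begin{cor}
Let $d\omega$ be surface measure on $S^{n-1}$ and let $\norm f_{L^2(S^{n-1})}=1$. Let $w$ be a locally integrable semialgebraic weight and $X$ a semialgebraic set in $\R^n$. Then for $2<p<\infty$, with constants depending only on $n$, $p$ and the complexity,
$$\big\|\widehat{fd\omega}\big\|_{L^p(w)}\lesssim\sup_{r\geq1}\sup_{T_r}r^{-\frac{n-1}2}w(T_r)^{1/p},\qquad
\int_X\big|\widehat{fd\omega}\big|^2\lesssim\sup_{\text{lines }l}|l\cap X|.$$
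Here $T_r$ ranges over tubes of radius $r$ and length $r^2$.
\end{cor}

\begin{proof}
On a large flat torus apply Theorems \ref{main} and \ref{MT} to $w(x/h)1_{|x|\leq1}$ and to $hX\cap\{|x|\leq1\}$. Use the quasimode $h^{-\frac{n-1}2}\chi(x)\widehat{fd\omega}(x/h)$, with $\chi$ a fixed cutoff, and let $h\to0$.
\end{proof}

\section{Model examples}\label{examples}

The lower bound comes from transplanting the flat quasimodes of \cite{T} to $M$.

\begin{prop}
For every integrable weight, $N_p(w)\gtrsim\tau_p(w)$.
\end{prop}

\begin{proof}
Fix $x_0$ and a unit vector $\omega_0$ at $x_0$. Let $r_1$ be half the injectivity radius and put $\varphi(x,\omega)=-\dist(x,\exp_{x_0}r_1\omega)$ for unit $\omega$. With $\chi$ a fixed cutoff near $x_0$, set
$$u(x)=\rho^{-\frac{n-1}2}\theta^{1-n}\chi(x)\int_{|\omega-\omega_0|<\theta}e^{\frac ih\varphi(x,\omega)}\,d\omega.$$
Since $|d_x\varphi|=1$, the function $h^{-1}(h^2\Delta-1)u$ has the same form with another smooth amplitude. The mixed Hessian of $\varphi$ has rank $n-1$. H\"ormander's $L^2$ estimate \cite[Section 2.1]{S} therefore bounds both $L^2$ norms by $C\rho^{-\frac{n-1}2}\theta^{1-n}(h\theta)^{\frac{n-1}2}=C$. Spectral localisation changes $u$ by $O(h^\infty)$ uniformly.

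Now $\partial_\omega\varphi(\cdot,\omega_0)$ vanishes on the geodesic $\exp_{x_0}t\omega_0$, and $\partial^2_\omega\varphi=O(\dist(x,x_0))$. Within $c\rho$ of the segment $|t|\leq cL$, the phase thus varies over the cap by $O(c\rho\theta+cL\theta^2)=O(ch)$. For small $c$ we get $|u|\gtrsim\rho^{-\frac{n-1}2}$ there. Any $L$-tube is covered by $O(1)$ such sets.
\end{proof}

For arbitrary sets the reverse inequality can fail by a power. The next example is of the type introduced in \cite{BBCRV}.

\begin{example}
Suppose $p\geq2$ and $(p-2)((n-1)p+6)<4p$, and put $\kappa=\frac12-\frac1p$. For large $N$ define $r$ by $r^{2-(n-1)p\kappa}=N^{-3}$, and set $h=r^6$ and $\eta=\sqrt h/(Nr)$. On a large flat torus, with $x=(x_1,x_2,x'')$ and $\chi=1$ on the unit ball, let
$$u=\chi(x_1)\chi\Big(\frac{rx_2}{\sqrt h}\Big)\chi\Big(\frac{x''}{\sqrt h}\Big)\sum_{j=1}^Ne^{\frac ih(x_1\sqrt{1-j^2\eta^2}+x_2j\eta)}.$$
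The terms are almost orthogonal, so the quasimode norm is $O\big((Nh^{\frac{n-1}2}/r)^{1/2}\big)$. Let $X$ be the part of the box $|x_1|\leq1$, $|x_2|\leq\sqrt h/r$, $|x''|\leq\sqrt h$ where
$$\dist(x_1,4\pi N^2r^2\mathbb Z)\leq r^2/2,\qquad\dist(x_2,2\pi Nr\sqrt h\,\mathbb Z)\leq r\sqrt h/2.$$
Then $|u|\approx N$ on $X$, and $X$ has density about $N^{-3}$ in the box. Hence
$$N_p(1_X)\gtrsim N^{1/2}r^\kappa\cdot N^{-3/p}h^{-(n-1)\kappa/2}.$$
On the other hand $|T\cap X|\lesssim\rho^{n-1}(\min(L,r^2)+LN^{-3})$. For tubes within angle $\pi/3$ of the $x_1$ axis this follows by slicing in $x_1$, and other tubes meet the box in length $O(r^2)$. So $\tau_p(1_X)\lesssim N^{-3/p}h^{-(n-1)\kappa/2}$. Our assumption on $p$ makes the ratio $N^{1/2}r^\kappa$ a positive power of $1/h$.
\end{example}

\section{Finding the correct scale}\label{scale}

Below, definable means definable in the o-minimal structure $\R_{\rm an,exp}$. We use definable choice and the uniform finiteness and monotonicity theorems \cite{DM}, together with three further facts.
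\begin{itemize}
\item[(F1)] Integrals of integrable globally subanalytic functions are definable functions of the parameters \cite{CM}.
\item[(F2)] Each member of a definable family of subsets of $\R^N$ is a union of a bounded number of pieces, in each of which any two points $a,b$ are joined by an arc of length at most $C_N|a-b|$ \cite{KP}.
\item[(F3)] If a member of a definable family of subsets of $\R^n$ occupies a proportion $\sigma$ of a ball of radius $r$, then its intersection with that ball contains a ball of radius $c\sigma r$. Indeed the boundary of the intersection is covered by $O(\epsilon^{1-n})$ balls of radius $\epsilon r$ \cite[Chapter 5]{YC}.
\end{itemize}

\subsection{Localisation and averages}
We may assume that $\int w>0$ and that $w$ is supported in a small coordinate ball $|x|\leq r_0$ where $g$ is close to the identity. Extend $g$ from $|x|\leq10r_0$ to a metric on $\R^n$ that is close to Euclidean, and Euclidean outside a compact set. Let $H=-h^2\partial_jg^{jk}\partial_k$, and let $\Phi_t$ be the Hamiltonian flow of $|\xi|_g^2$. We write $\Op(a)=a(x,hD)$ for left quantisation and use the calculus of \cite[Chapter 4]{Z}. Unmarked norms of functions are $L^2$ norms.

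Put $\Omega=\{|x|\leq2r_0,\ \frac14\leq|\xi|\leq4\}$. Fix a cutoff $\psi=\psi_1(x)\psi_2(\xi)$ supported in the interior of $\Omega$ and equal to one near $\{|x|\leq r_0,\ \frac13\leq|\xi|\leq3\}$. Let $Ju=\chi|g|^{1/4}u$, where $\chi$ is supported in $|x|\leq4r_0$ and equals one on $|x|\leq3r_0$. For $u\in\mathcal Q_h$ the function $v=Ju$ satisfies
$$\norm v+h^{-1}\norm{(H-1)v}\lesssim1,\qquad v=\Op(\psi)v+O(h^\infty)\ \text{ on }\operatorname{supp}w.$$
Uniform $O(h^\infty)$ errors are harmless, because $w(M)\lesssim h^{-n}\tau_p(w,h)^p$.

Let $\ell_0\ll r_0$ be a constant in the analytic case. In the smooth case let $\ell_0$ be a small fixed positive power of $h$.

For an invertible matrix $S$ and $0\leq i\leq n$ define the ellipsoidal averages
$$W_i(x,S)=\int\phi_i(y)\,w(x+Sy)\,dy,\qquad\phi_i(y)=(1+|y|^2)^{i-2n}.$$
They are smooth, positive, increasing in $i$, and definable by (F1). Putting derivatives on the kernel gives
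\begin{equation}\label{dW}
|\partial_{x,S}^\alpha W_i|\lesssim\|S^{-1}\|^{|\alpha|}W_i.
\end{equation}
If $x(t)$ is the projection of a trajectory starting in $\Omega$ and $h\leq L\leq\ell_0$, then
\begin{equation}\label{tube}
\int_0^LW_i(x(t),\rho I)\,dt\lesssim\rho^{1-n}\sup_{L\text{-tubes }T}w(T)=\rho^{\frac{(n-1)(p-2)}2}\tau_p(w,L)^p.
\end{equation}
Indeed the integrated kernel is $O(\rho^{1-n}j^{1-2n})$ at distance $j\rho$ from the segment. The part of $\operatorname{supp}w$ within that distance is covered by $O(j^n)$ tubes, and we sum over dyadic $j\geq1$.

We choose large constants $R$, then $\Lambda$, then $C_0$, depending only on $g$ and $n$. For the rest of this section fix a scale $C_0h\leq L\leq\ell_0$ and a number $A_L>0$. Put
$$G_i=(1+W_i/A_L)^{-1/4},\qquad\text{so that}\quad0<G_i\leq1,\quad|\nabla_{x,S}G_i|\lesssim\|S^{-1}\|.$$
The transverse directions are those in
$$Z_L=\big\{(x,\xi)\ \big|\ |\langle\xi,d_xG_i(x,S)\rangle_{g}|>\Lambda\theta\|S^{-1}\|\text{ for some }i\text{ and some }\norm S\leq4\rho\big\}.$$
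For $L\leq t\leq\ell_0$ we use the phase space norm
$$|(x,\xi)|_t=\frac{|x|}{t\theta}+\frac{|\xi|}\theta,$$
noting that $L\theta=\rho$. Since $\Phi_s-\mathrm{Id}=O(s)$ in $C^\infty$, the maps $\Phi_s$ with $|s|\leq3t$ have bounded derivatives of all orders in this norm, for bounded $\xi$. Let $\mathcal S_L$ be the class of bounded symbols, supported where $|\xi|\lesssim1$, whose derivatives are bounded with respect to $|\cdot|_L$. Measuring distance in $|\cdot|_L$, define
\begin{align*}
\E^0_L&=\{\zeta\in\Omega\mid\dist(\Phi_s\zeta,Z_L)<12\text{ for some }|s|\leq L\},\\
\E_L&=\{\zeta\in\Omega\mid\dist(\Phi_s\zeta,Z_L)<R\text{ for some }|s|\leq3L\}.
\end{align*}

\subsection{Transverse directions}

\begin{prop}\label{trans}
If $a\in\mathcal S_L$ is supported in $\E_L$, then for $E\in\R$ and $f\in H^2(\R^n)$
$$\norm{\Op(a)f}\lesssim(L/\ell_0)^{1/2}\big(\norm f+\ell_0h^{-1}\norm{(H-E)f}\big).$$
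The constant does not depend on $A_L$.
\end{prop}

\begin{proof}
\emph{Step 1.} We split $\E_L$ into $O(1)$ sets $\E^j$ such that, for a constant $C_1$,
\begin{equation}\label{noreturn}
|\Phi_t\zeta-\zeta'|_t>R\qquad\text{for }\zeta,\zeta'\in\E^j,\quad C_1L\leq t\leq\ell_0.
\end{equation}
After a first splitting and a rotation, all directions are close to the positive $x_1$ direction. Let $\pi(\zeta)$ be the point of phase space where the trajectory of $\zeta$ meets $x_1=0$. Divide the range of $\pi$ into cubes $Q$ of side $\theta$, and the $x_1$ axis into intervals $I$ of length $\ell_0$. Label each $\zeta$ by its pair $(Q,I)$.

If two points violate \eqref{noreturn}, their cubes are $O(\theta)$ apart and their intervals are $O(\ell_0)$ apart. After colouring the labels periodically with $O(1)$ colours, it therefore suffices to split the points that share one label.

Let $x'=\gamma(x_1)$ be the path of one of these points. In the analytic case $\gamma$ belongs to a definable family. In the smooth case replace $\gamma$ by a Taylor polynomial of fixed degree that approximates it to $O(h)$ in $C^1$ within $O(\ell_0)$ of $I$. Use the coordinates $x_1$ and $y=x'-\gamma(x_1)$. In this range of $x_1$, every trajectory with $\pi$ within $O(\theta)$ of $Q$ satisfies
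\begin{equation}\label{cone}
\dot x_1\approx1,\qquad|\dot y|\lesssim\theta.
\end{equation}

To each $\zeta$ attach a point $(\tilde x,\tilde\xi)\in Z_L$ as in the definition of $\E_L$, and $i,S$ as in the definition of $Z_L$. The trajectory of $(\tilde x,\tilde\xi)$ satisfies \eqref{cone}. So for large $\Lambda$ the pair $(\tilde x,S)$ gives a point of
$$\Gamma_i=\Big\{\Big(\frac{x_1}L,\frac y\rho,\frac S\rho,G_i\Big)\ \Big|\ |x|\leq3r_0,\ \norm S\leq4\rho,\ |\partial_{x_1}G_i|>c\Lambda\theta\|S^{-1}\|\Big\},$$
where $\partial_{x_1}$ is taken with $y$ fixed. Write the points of $\Gamma_i$ as $(X_1,Y)$ with $X_1=x_1/L$.

On this part of a smooth graph we have $L|\partial_{x_1}G_i|>c\Lambda\rho\|S^{-1}\|$. Also $\rho|\nabla_{y,S}G_i|\lesssim\rho\|S^{-1}\|$ and $\rho\|S^{-1}\|\geq\frac14$. Its tangent vectors therefore satisfy $|dX_1|\lesssim\Lambda^{-1}|dY|$.

The sets $\Gamma_i$ form a definable family, with $s,h,L,A_L,\gamma$ among the parameters. Split them by (F2), and split the points $\zeta$ accordingly. For two points of one piece, integration along a short arc gives
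$$|X_1-X_1'|\lesssim\Lambda^{-1}\big(|X_1-X_1'|+|Y-Y'|\big).$$
The coordinates $S/\rho$ and $G_i$ are bounded, so for large $\Lambda$
$$|\tilde x_1-\tilde x_1'|\lesssim\Lambda^{-1}\big(|\tilde y-\tilde y'|/\theta+L\big).$$
Suppose $|\Phi_t\zeta-\zeta'|_t\leq R$ with $L\leq t\leq\ell_0$. By \eqref{cone}, and because $\theta\leq C_0^{-1/2}$ is small,
$$|\tilde y-\tilde y'|\lesssim t\theta,\qquad|\tilde x_1-\tilde x'_1|\geq ct-CL.$$
None of these constants depends on $\Lambda$. For large $\Lambda$ we conclude that $t\lesssim L$, which proves \eqref{noreturn}.

\emph{Step 2.} By a partition of unity we may assume that $a$ is supported within $|\cdot|_L$-distance $1$ of one $\E^j$. Let $H_0=H+O(h^2)$ be the Weyl quantisation of $|\xi|_g^2$ and put $U(t)=e^{-itH_0/h}$. We claim that
\begin{equation}\label{decay}
\norm{\Op(a)U(t)\Op(a)^\star}_{L^2\to L^2}\lesssim(1+|t|/L)^{-2},\qquad|t|\leq\ell_0.
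\end{equation}
Since $\rho\theta=h$, the operator $\Op(a)$ is bounded. Taking adjoints if necessary, we may assume $t\geq C_1L$.

Choose a real symbol $b$ with bounded derivatives in $|\cdot|_t$, equal to one within $|\cdot|_t$-distance $2$ of $\E^j$ and supported within distance $3$. The effective semiclassical parameter of this class is $h/(t\theta^2)=L/t$. In the left composition formula for $\Op(a)(1-b^w)$, only $\xi$ derivatives fall on $a$ and only $x$ derivatives on the left symbol of $b^w$. Each order again gains $L/t$, so
$$\Op(a)=\Op(a)b^w+O((L/t)^\infty).$$
For $0\leq s\leq t$ the symbol $b_s=b\circ\Phi_s$ lies in the same class as $b$. The second order term in a Weyl commutator vanishes, so
$$\tfrac ih[H_0,b_s^w]=\{|\xi|_g^2,b_s\}^w+O\big(h^2(t\theta)^{-3}\big).$$
Integrating in $s$ and using $h=L\theta^2$ gives $U(-t)b^wU(t)=b_t^w+O((L/t)^2)$. If $R$ is large, \eqref{noreturn} shows that $b_t$ and $b$ have disjoint supports. Hence $b^wU(t)b^w=O((L/t)^2)$, and \eqref{decay} follows.

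By $TT^\star$ and Young's inequality, \eqref{decay} gives
$$\int_0^{\ell_0}\norm{\Op(a)U(t)f}^2dt\lesssim L\norm f^2.$$
To finish, apply $\Op(a)$ to
$$f=e^{itE/h}U(t)f+\frac ih\int_0^te^{isE/h}U(s)(H_0-E)f\,ds$$
and take the $L^2$ norm over $0\leq t\leq\ell_0$.
\end{proof}

\subsection{Tangent directions}
Call $A_L$ \emph{admissible} if every trajectory starting in $\Omega$ has $W_n(x(t),\rho I)\leq A_L$ at some time $0\leq t\leq L/(8\Lambda)$. By \eqref{tube}, for large $C$ the number
\begin{equation}\label{AL}
A_L=CL^{-1}\rho^{\frac{(n-1)(p-2)}2}\tau_p(w,L)^p
\end{equation}
is admissible, as is any larger number. We now assume that $A_L$ is admissible.

Along a trajectory avoiding $Z_L$ we have $|\frac d{dt}G_n(x(t),\rho I)|\leq2\Lambda/L$. Hence $G_n(x,\rho I)\geq2^{-1/4}-\frac14$ whenever $(x,\xi)\in\Omega\setminus\E_L^0$, and so
\begin{equation}\label{light}
W_n(x,\rho I)\lesssim A_L\qquad\text{on }\Omega\setminus\E^0_L.
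\end{equation}

Let $\chi_z$, $z\in\frac\rho n\mathbb Z^n$, be a standard partition of unity with $\chi_z$ supported in $B(z,\rho)$. Call $z$ \emph{light} if some $(x,\xi)\in\Omega\setminus\E_L^0$ has $|x-z|\leq\rho$. The set
$$K_z=\{\xi\mid|\xi|\leq4,\ (x,\xi)\notin Z_L\text{ for all }x\in B(z,10\rho)\}$$
is convex and symmetric, and for large $\Lambda$ it contains the ball $|\xi|_{g(z)}\leq\sqrt n\,\theta$. By John's theorem there are a $g(z)$-orthonormal basis $e_i$ and numbers $0<s_1\leq\dots\leq s_n\leq\rho$ such that the matrix $S_z$ with columns $s_ie_i$ satisfies
$$\{|S_z^T\xi|\leq h\}\subset K_z\subset\{|S_z^T\xi|\leq\sqrt n\,h\}.$$

\begin{prop}\label{tang}
If $z$ is light, $f\in C_c^\infty(B(z,\rho))$ and $2\leq q<\infty$, then
\begin{equation}\label{equi}
\int|f|^qw\lesssim A_L\sum_{|\alpha|\leq n}\int|(S_z^T\nabla)^\alpha f|^q.
\end{equation}
The same holds with $w$ replaced by $W_1(\cdot,rI)$ for any $0<r\leq2\rho$.
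\end{prop}

\begin{proof}
We first show that
\begin{equation}\label{thin}
W_0(x,S_z)\lesssim A_L,\qquad x\in B(z,3\rho),
\end{equation}
by lengthening the axes one at a time, shortest first. Let $S^i$ be the matrix with columns $\rho e_1,\dots,\rho e_i,s_{i+1}e_{i+1},\dots,s_ne_n$. Then $\|(S^{i-1})^{-1}\|\approx1/s_i$, and the covector $(h/s_i)g(z)e_i$ lies in $K_z$. On $B(z,10\rho)$ the metric varies by $O(\rho)=O(\theta)$. It follows that on this ball
$$|\partial_{e_i}G_{i-1}(\cdot,S^{i-1})|\lesssim\theta/h=1/\rho.$$
With $G=G_{i-1}(x,S^{i-1})$ we thus have $G_{i-1}(x+te_i,S^{i-1})\leq2G$ for $0\leq t\leq cG\rho$.

For $s\leq\rho$, the inequality $\phi_{i-1}(y)\leq(1+y_1^2)^{-1}\phi_i(y)$ gives
$$\int_0^\rho\phi_{i-1}\Big(\frac{y_1-t}s,y'\Big)\frac{dt}s\lesssim\phi_i\Big(\frac{y_1}\rho,y'\Big).$$
So the mean of $W_{i-1}(x+te_i,S^{i-1})$ over $0\leq t\leq\rho$ is $O(W_i(x,S^i))$. Combining the two facts,
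$$G_{i-1}(x,S^{i-1})^{-3}\lesssim G_i(x,S^i)^{-4}.$$
Since $z$ is light, \eqref{light} gives $G_n(x,S^n)\gtrsim1$. After $n$ steps we reach $G_0(x,S_z)\gtrsim1$, which is \eqref{thin}.

Sobolev embedding on the unit ball gives
$$|f(x)|^q\lesssim\sum_{|\alpha|\leq n}\int_{|y|\leq1}|(S_z^T\nabla)^\alpha f(x+S_zy)|^q\,dy.$$
Multiply by $w(x)$ and integrate. By \eqref{thin}, the mean of $w$ over $x+S_zB(0,1)$ is $O(A_L)$ for $x\in B(z,\rho)$, and \eqref{equi} follows.

The same bound holds for the means of $W_1(\cdot,rI)=\int\phi_1(y)w(\cdot+ry)\,dy$. The part with $|ry|\leq\rho$ is covered by \eqref{thin}, and the rest is pointwise $O(W_n(\cdot,\rho I))=O(A_L)$.
\end{proof}

Call a symbol $a=\sum_za_z$ \emph{adapted} at scale $L$ if the sum is over light $z$, and the $a_z$ are bounded in $\mathcal S_L$ and supported in $B(z,\rho)\times CK_z$. Divide the lattice into $O(1)$ classes, within each of which the balls $B(z,\rho)$ are disjoint. The \emph{derived symbols} of $a$ are the sums over one class of
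$$\big(S_z^T(\nabla_x+i\xi/h)\big)^\alpha a_z,\qquad|\alpha|\leq n.$$
They lie in $\mathcal S_L$ and are supported in the union of the supports of the $a_z$. Applying \eqref{equi} to each $\Op(a_z)v$ gives
\begin{equation}\label{derived}
\int|\Op(a)v|^qw\lesssim A_L\sum_{a'\text{ derived}}\norm{\Op(a')v}_{L^q}^q.
\end{equation}

\section{From one scale to all scales}\label{sum}

Fix $L_1\leq\ell_0$. We use the scales $L=4^{-j}L_1\geq C_0h$, the smallest being $L_0\approx h$, and an admissible $A_L$ at each. Let $\mu\in C_c^\infty(\R^n)$ equal one near $|\xi|\leq\sqrt n$, and set
$$\mu_L(x,\xi)=\sum_{z\text{ light}}\chi_z(x)\,\mu(S_z^T\xi/h).$$
If $(x,\xi)\in\Omega\setminus\E_L^0$ and $\chi_z(x)\neq0$, then $z$ is light and $\xi\in K_z$. So $\psi(1-\mu_L)$ is supported in $\E_L$. We decompose
\begin{equation}\label{split}
\psi=\psi\mu_{L_1}+\sum_{L_0<L\leq L_1}\psi\big[\mu_{L/4}(1-\mu_L)-\mu_L(1-\mu_{L/4})\big]+\psi(1-\mu_{L_0}).
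\end{equation}
For adjacent scales $L,L'$, the symbol $\psi\mu_L(1-\mu_{L'})$ is adapted at scale $L$ and its derived symbols are supported in $\E_{L'}$. Both propositions of Section \ref{scale} apply to it. The first term of \eqref{split} is adapted at scale $L_1$. The last term is supported in $\E_{L_0}$, and it satisfies \eqref{derived} if we use all $z$, take $S_z=hI$, and replace $A_L$ by
$$A_*=\sup_xW_0(x,hI)\lesssim h^{\frac{(n-1)p}2-n}\tau_p(w,h)^p.$$

Taking $L_1=\ell_0$ and using the triangle inequality, we obtain
\begin{equation}\label{triangle}
N_2(w)\lesssim\ell_0^{-1/2}\Big((hA_*)^{1/2}+\sum_L(LA_L)^{1/2}\Big).
\end{equation}
With the choice \eqref{AL}, this proves Theorem \ref{main}(c) for $p=2$.

\subsection{The case $p>2$}
Since $\Op(\psi)v$ has frequency $O(1/h)$, up to a negligible error we have
\begin{equation}\label{smooth}
\int|\Op(\psi)v|^pw\lesssim\int|\Op(\psi)v|^p\,W_0(x,hI)\,dx.
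\end{equation}
If $p\geq p_c$, Sogge's bound $\norm u_{L^p}\lesssim h^{-F(1)}$ and the bound for $A_*$ finish the proof. So let $2<p<p_c$, choose $A_L$ by \eqref{AL}, and fix $2<q_0<p<q_1<p_c$. For $q\in\{q_0,q_1\}$ put
$$\kappa=(n-1)\big(\tfrac12-\tfrac1q\big)\in\big(0,\tfrac2q\big),\qquad n_L=L^{1/q}\rho^{-\kappa}.$$
In the analytic case take $L_1=\ell_0$. In the smooth case take $L_1=h^\epsilon$, and let $\ell_0$ be so small a power of $h$ that $L_1^\kappa\leq\ell_0^{2/q}$ for both values of $q$.

Every derived symbol of a term of \eqref{split} gives an operator bounded on $L^\infty$. Indeed it is locally a sum of $O(1)$ products of a bounded function of $x$ and a Fourier multiplier. Each multiplier is built from finitely many linear rescalings of fixed test functions, so its kernel has bounded $L^1$ norm. By \eqref{derived} and Sogge's bound, the first term of \eqref{split} therefore contributes at most
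\begin{equation}\label{top}
CA_{L_1}^{1/p}h^{-F(1/2)}\lesssim L_1^{-1/2}\tau_p(w,L_1).
\end{equation}

The other terms fall into $O(1)$ sequences indexed by $L$. Fix one, and let $D_L=\Op(a_L')J$, where $a'_L$ is a derived symbol of its term at scale $L$. We claim that
\begin{equation}\label{lq}
\sum_Ln_L^{-q}\norm{D_Lu}_{L^q}^q\lesssim1,\qquad u\in\mathcal Q_h.
\end{equation}
Let $P=\sqrt\Delta$. The components of $u$ in unit spectral windows have summable norms. So we may take $u=\varrho(P-\lambda)f$, where $\norm f\leq1$ and $\frac12\leq h\lambda\leq2$. Here $\varrho$ is a real Schwartz function, positive on $[0,1]$, whose Fourier transform has small support.

Split the wave group representation of $\varrho^2(P-\lambda)$ into pieces $\Pi_\ell$ with $|t|\approx\ell$, for dyadic $h\leq\ell\leq1$. The first piece covers $|t|\lesssim h$. Each $\Pi_\ell$ is a spectral multiplier of size $O(\ell(1+\ell|P-\lambda|)^{-2})$. By the half wave parametrix and stationary phase \cite[Section 5.1]{S}, its kernel is $O((h\ell)^{-\frac{n-1}2})$. Hence
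$$\norm{D_L\Pi_\ell D_{L'}^\star}_{L^1\to L^\infty}\lesssim(h\ell)^{-\frac{n-1}2}.$$
Proposition \ref{trans} gives $\norm{D_L1_I(P)}^2_{L^2\to L^2}\lesssim L/\ell_0$ for intervals $I\subset[0,4/h]$ of length at most $1/\ell_0$. Summing over such intervals, and bounding the spectrum above $4/h$ trivially, we find
$$\norm{D_L(1+\ell|P-\lambda|)^{-1}}_{L^2\to L^2}^2\lesssim\min\big(1,\ L/\ell+L/\ell_0\big).$$
This gives an $L^2\to L^2$ bound for $D_L\Pi_\ell D_{L'}^\star$. Interpolating and summing in $\ell$, we get for $L\leq L'$
\begin{multline*}
\norm{D_L\varrho^2(P-\lambda)D_{L'}^\star}_{L^{q'}\to L^q}\\
\lesssim h^{-\kappa}\Big(\sum_{\ell}\ell^{-\kappa}\min(\ell,L)^{\frac1q}\min(\ell,L')^{\frac1q}+(LL')^{\frac1q}\ell_0^{-\frac2q}\Big)
\lesssim n_Ln_{L'}(L/L')^{c}
\end{multline*}
for any $0<c<\min(\frac\kappa2,\frac1q-\frac\kappa2)$. The second term in the bracket comes from $\ell>\ell_0$ and is controlled by our choice of $L_1$ and $\ell_0$. Young's inequality on the scales and $TT^\star$ now give \eqref{lq}.

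Normalise $\tau_p(w)=1$. Let $u_L$ be the term at scale $L$ of our sequence applied to $v$, and put $b_L=\rho^{-\frac{n-1}2}$. Then $A_Ln_L^q\lesssim b_L^{q-p}$, and likewise for $A_*$ at scale $L_0$. By \eqref{derived} and \eqref{lq}, the function
$$B=\Big(\sum_{q\in\{q_0,q_1\}}\sum_Lb_L^{p-q}|u_L|^q\Big)^{1/p}$$
satisfies $\int B^pw\lesssim1$. At each point
$$|u_L|\leq B\min_{q\in\{q_0,q_1\}}(b_L/B)^{1-p/q}.$$
The $b_L$ form a geometric progression and the two exponents have opposite signs, so $\sum_L|u_L|\lesssim B$. Together with \eqref{top}, this proves parts (a) and (c) of Theorem \ref{main}. \qed

\subsection{The case $p=2$ for sets}
We prove Theorem \ref{MT} by finding smaller admissible numbers. Let $w=1_X$ and fix a trajectory $x(t)$, $0\leq t\leq L$. Let $I(r,\sigma)$ be the set of times at which $X\cap B(x(t),r)$ contains a ball of radius $\sigma r$. It is empty unless $\sigma\leq1$ and $\sigma r\lesssim\ell_X$. We claim that
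\begin{equation}\label{times}
|I(r,\sigma)|\lesssim r+\ell_X\sigma^{-1/2}.
\end{equation}

This set is a union of $O(1)$ intervals. Suppose one has length $l\geq Cr$ with $C$ large, and choose the centres $y(t)$ of the balls definably. The definable function $y-x$ is bounded by $r$. On each of $O(1)$ subintervals it is $C^2$, and the components of its first two derivatives are monotone and of constant sign. So on some interval of length comparable to $l$,
$$|\dot y-\dot x|\lesssim r/l,\qquad|\ddot y-\ddot x|\lesssim r/l^2.$$
There $|\dot y|\approx1$, and $y$ solves the geodesic equation up to $O(r/l^2)$. A geodesic with the same initial position and velocity stays within $\sigma r$ of $y$, and hence in $X$, for time $c\sigma^{1/2}l$. Thus $\sigma^{1/2}l\lesssim\ell_X$, proving \eqref{times}.

Now $W_n(x,\rho I)\lesssim\sum_jj^{-n}\sigma_j$, where $j\geq1$ is dyadic and $\sigma_j$ is the density of $X$ in $B(x,j\rho)$. If $W_n(x(t),\rho I)>A$, then $\sigma_j\gtrsim jA$ for some $j$. By (F3), $t\in I(j\rho,cjA)$, which requires $j^2A\rho\lesssim\ell_X$. By \eqref{times}, such times have total measure
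$$O\big((\rho\,\ell_X/A)^{1/2}+\ell_XA^{-1/2}\big).$$
Since also $W_n\lesssim1$, for large $C$ the numbers defined by
$$LA_L=C\min\big(L,\ \ell_X^2/L+\ell_X\theta\big)$$
are admissible. Their square roots sum geometrically, giving $\sum_L(LA_L)^{1/2}\lesssim\ell_X^{1/2}$. By (F3), $X$ has density $O(\ell_X/r)$ in any ball of radius $r$, so $hA_*\lesssim\ell_X$. Theorem \ref{MT} follows from \eqref{triangle}. \qed

\subsection{The case $p=2$ for weights}
It remains to prove Theorem \ref{main}(b). Here we use the equation to obtain orthogonality between the scales. Take $L_1=\ell_0\approx1$ and
$$e(L)=\sup_{L'}\tau_2(w,L')\min(L/L',L'/L)^{1/20},\qquad A_L=Ce(L)^2/L.$$
Then $\sum_Le(L)^2\lesssim\int_h^1\tau_2(w,L)^2\,dL/L$. For $h\leq r\leq\rho$ write $\ell=r^2/h$, so that $1\leq A_\ell/A_L\leq(\rho/r)^{11/5}$.

We first extend \eqref{light} to
\begin{equation}\label{lightr}
W_1(x,rI)\lesssim A_\ell\qquad\text{on }\Omega\setminus\E_L^0.
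\end{equation}
Let $G=G_1(x,rI)$. Along the trajectory, $G_1(x(t),rI)\leq2G$ for $0\leq t\leq t_*=\min(\ell,cGr/\theta)$. By \eqref{tube} at scale $\ell$ we get $G^{-4}t_*\lesssim\ell A_\ell/A_L$. So either $G^{-4}\lesssim A_\ell/A_L$, or
$$G^{-3}\lesssim(r/\rho)A_\ell/A_L\leq(A_\ell/A_L)^{3/4}.$$
Both alternatives give \eqref{lightr}.

Next we choose cutoffs that vary slowly along the flow. Take $\tilde c\in\mathcal S_L$ equal to one on $\bigcup_{|s|\leq L}\Phi_s\E_L^0$ and supported within $|\cdot|_L$-distance $1$ of this set. Let $c_L$ be a smooth average of $\tilde c\circ\Phi_s$ over $|s|\leq L$. Then $c_L=1$ on $\E_L^0$, the symbol $\psi c_L$ is supported in $\E_L$, and both $c_L$ and $L\{|\xi|_g^2,c_L\}$ lie in $\mathcal S_L$. For $a=\psi c_L$ the composition formula gives
$$[H,\Op(a)]=\Op\big(-ih\{|\xi|_g^2,a\}-h^2g^{jk}\partial_{x_j}\partial_{x_k}a\big)+O(h),$$
and the symbol on the right lies in $(h/L)\mathcal S_L$. By Proposition \ref{trans}, the function $v_L=\Op(\psi c_L)v$ satisfies
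\begin{equation}\label{vL}
\norm{v_L}\lesssim L^{1/2},\qquad\norm{(H-1)v_L}\lesssim hL^{-1/2}.
\end{equation}
This also holds for $L=4L_1$ if we set $c_{4L_1}=1$.

For $L_0<L\leq4L_1$ put $u_L=v_L-v_{L/4}$ and $f_L=v_L+v_{L/4}$. Then
$$|\Op(\psi)v|^2=|v_{L_0}|^2+\sum_L\operatorname{Re}(u_L\bar f_L).$$
Let $w_r(x)=W_0(x,rg(x)^{-1/2})$ and $V_r(x)=W_1(x,rg(x)^{-1/2})$. These are comparable to $W_0(x,rI)$ and $W_1(x,rI)$. We have $\int w_h|v_{L_0}|^2\lesssim hA_*\lesssim e(h)^2$. By \eqref{smooth} it therefore suffices to prove
\begin{equation}\label{goal}
\Big|\int w_hu_L\bar f_L\Big|\lesssim e(L)^2.
\end{equation}

The symbol of $u_L$ is $\psi c_L(1-c_{L/4})-\psi c_{L/4}(1-c_L)$. Once split by the $\chi_z$, its two terms are adapted at scales $L/4$ and $L$ respectively. Let $U$ be the union of the spatial projections of their supports. On $U$ we have $V_r\lesssim A_\ell$ by \eqref{lightr}, and in particular $w_\rho\lesssim A_L$. So \eqref{goal} holds with $w_\rho$ in place of $w_h$, by \eqref{vL}.

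To pass from $w_\rho$ to $w_h$ we use the identity $\nabla\phi_1=-(4n-2)y\phi_0$. With \eqref{dW} it gives
$$r\partial_rw_r=-\frac{r^2}{(4n-2)h^2}HV_r+O(rV_r).$$
Integrating by parts,
\begin{multline}\label{parts}
\Big|\int r\partial_rw_r\,u_L\bar f_L\Big|\lesssim\frac{r^2}{h^2}\int V_r\big(|u_L||(H-1)f_L|+|(H-1)u_L||f_L|\big)\\
+r^2\int|\langle dV_r,du_L\rangle_g||f_L|+r\int V_r|u_L||f_L|.
\end{multline}

Let $\norm\cdot_r$ be the $L^2$ norm with weight $\tilde V=(V_r+A_L)1_U\lesssim A_\ell$, and put $e=e(L)(\rho/r)^{1/10}$. Propositions \ref{trans} and \ref{tang} give $\norm{u_{L'}}_r\lesssim(L'A_{L'})^{1/2}\lesssim e$ for $\ell\leq L'\leq L$. By \eqref{vL}, $\norm{v_{L'}}_r\lesssim e$ for $L'\approx\ell$. Telescoping, and using \eqref{vL} again, we obtain
$$\norm{f_L}_r\lesssim e\log(2\rho/r),\qquad\frac{r^2}{h^2}\big(\norm{(H-1)f_L}_r+\norm{(H-1)u_L}_r\big)\lesssim\frac r\rho\,e.$$

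For the gradient term, let $\Op(a_z)v$ be one of the local pieces of $u_L$. For $x$ in its support and $\xi\in K_z$, the definition of $K_z$ gives
$$|\langle\xi,dV_r\rangle_g|\lesssim\tilde V\,(1+V_r/A_L)^{1/4}\,\theta/r\lesssim\tilde V\,(\rho/r)^{11/20}\,\theta/r.$$
The contribution of differentiating $g(x)^{-1/2}$ is $O(V_r)$, and is included because $\theta/r\geq1$. Since $K_z$ contains the ellipsoid $|S_z^T\xi|\leq h$, it follows that
$$r^2\big|\langle dV_r,d\Op(a_z)v\rangle_g\big|\lesssim(r/\rho)^{9/20}\,\tilde V\,\big|S_z^T\nabla\Op(a_z)v\big|.$$
The function $\sum_z|S_z^T\nabla\Op(a_z)v|$ has $\norm\cdot_r$ norm $O(e)$, by the same argument as for $u_L$.

By Cauchy--Schwarz, the right side of \eqref{parts} is therefore at most
$$Ce^2(r/\rho)^{9/20}\log(2\rho/r)=Ce(L)^2(r/\rho)^{1/4}\log(2\rho/r).$$
Integrating against $dr/r$ over $[h,\rho]$ gives \eqref{goal}, and completes the proof of Theorem \ref{main}. \qed

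\end{document}
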